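\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}

\begin{document}

\title{A Classification Theorem for Analytic Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a solution of the Euler equations on $\R^2$ whose vorticity is analytic, bounded and integrable, and which moves without changing its shape. We show that it is radial unless it is stationary and has zero circulation. No condition is imposed on the sign of the vorticity, the angular velocity, or the stagnation points. In particular, there is no analytic counterpart of the Kirchhoff ellipse or of any other non-radial V-state. When the vorticity decays rapidly, the remaining solutions are sign-changing bound states of scalar field equations. We also show that, in a bounded domain with $n$ boundary components, a non-radial analytic steady flow is governed by at most $n$ semilinear elliptic equations. The classification holds in a Denjoy--Carleman class if and only if the class is quasianalytic.
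\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

Two-dimensional ideal flows are observed to organize into coherent vortices, and a first task for any theory of their long-time behavior is to say which vortices are possible. In a simply connected container, Elgindi, Huang, Said, and Xie \cite{EHSX} classified all analytic steady states. In the whole plane the question is richer, since a coherent vortex may also travel or rotate, and many non-circular rotating vortices are known. We show here that this variety disappears in the analytic class.

\subsection{The Euler Equations}
The vorticity $\omega$, velocity $u$, and stream function $\psi$ of a planar ideal flow satisfy
\begin{equation}\label{EE}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\omega,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. On $\R^2$ we work in the Yudovich class $\omega\in L^1\cap L^\infty$, with
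\begin{equation}\label{BS}
\nabla\psi(x)=\frac1{2\pi}\int_{\R^2}\frac{x-z}{|x-z|^2}\,\omega(z)\,dz .
\end{equation}
The velocity is then bounded and tends to zero at infinity. The \emph{circulation} is $\Gamma=\int\omega$.

\subsection{Relative Equilibria}
A \emph{relative equilibrium} is a vorticity whose evolution is given by a one-parameter group of rigid motions. It is stationary, or it translates, or it rotates with an angular velocity $c\neq0$ about a point, which we take to be the origin. Set, respectively,
\[
\Psi=\psi,\qquad \Psi=\psi-\ell,\qquad \Psi=\psi-\tfrac c2|x|^2,
\]
where $\ell\ne0$ is the linear stream function of the translation. In all three cases \eqref{EE} becomes
\begin{equation}\label{SE}
\{\Psi,\Delta\Psi\}:=\nabla^\perp\Psi\cdot\nabla\Delta\Psi=0 .
\end{equation}
We call a function $f$ \emph{radial} if $(x-z)^\perp\cdot\nabla f\equiv0$ for some $z\in\R^2$. Every radial vorticity is a relative equilibrium.

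There are many others. The elliptical patches of Kirchhoff rotate, as do the V-states of Burbea \cite{Burbea,HMV}. Rotating vorticities of class $C^2$ were constructed by Castro, C\'ordoba, and G\'omez-Serrano \cite{CCG}, and further non-uniform or smooth families appear in \cite{GHS,GHM,RS,EFR2}. Non-radial stationary flows with compact support were found in \cite{GPS,EFR1}. All of these vorticities have compact support, so none is analytic.

The known symmetry theorems rest on a sign condition or on a hypothesis about stagnation points. G\'omez-Serrano, Park, Shi, and Yao \cite{GPSY} proved that a smooth, non-negative, compactly supported vorticity rotating with $c\le0$ is radial. Following \cite{FWZ}, Fan, Wang, Xie, and Zhan \cite{FWXZ} extended this to all $\omega\in C^1\cap L^1\cap L^\infty$ for which
\begin{equation}\label{sign}
2c\le\inf\omega\qquad\text{or}\qquad 2c\ge\sup\omega ,
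\end{equation}
that is, for which $\Psi$ is subharmonic or superharmonic. The range $\inf\omega<2c<\sup\omega$, where the non-radial examples are found, is not covered. Results of the second kind are due to Hamel and Nadirashvili \cite{HN}, Ruiz \cite{Ruiz}, and Wang and Zhan \cite{WZ}, and, for finite energy flows with connected stagnation set, to De Regibus, Esposito, and Ruiz \cite{DER}.

The theorem of \cite{EHSX} needs neither kind of hypothesis. It states that a steady flow that is analytic on the closure of a bounded, simply connected domain is radial or satisfies
\begin{equation}\label{SL}
\Delta\psi=F(\psi)
\end{equation}
with a single function $F$. The same paper shows that this fails in annular domains and asks for the exact regularity under which it holds. Since then, Elgindi and Huang \cite{EH} have constructed smooth steady states near which no steady state satisfies \eqref{SL}, and Huang, Xie, and Zhang \cite{HXZ} have derived \eqref{SL} for analytic flows in an infinite channel with a non-stagnant far field.

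\subsection{Main Results}
Let $1=M_0\le M_1\le\cdots$ be a logarithmically convex sequence. The associated Denjoy--Carleman class $\Q$ consists of the smooth functions $f$, defined on open subsets of $\R$ or $\R^2$, such that on each compact set
\[
|\partial^\gamma f|\le C^{|\gamma|+1}\,|\gamma|!\,M_{|\gamma|+j}\qquad\text{for all }\gamma,
\]
with some $C$ and $j$. The choice $M_k=1$ gives the real-analytic functions, and $M_k=k!^{s-1}$ gives the Gevrey class $G^s$. The class is \emph{quasianalytic} if $\sum_k M_k/((k+1)M_{k+1})=\infty$. In the next three theorems $\Q$ is any quasianalytic class. The reader may take it to be the analytic class.

\begin{theorem}\label{main}
Let $\omega\in L^1\cap L^\infty(\R^2)$ be a relative equilibrium with $\psi\in\Q(\R^2)$. Then one of the following holds.
\begin{itemize}
\item $\omega$ is radial.
\item $\omega$ is stationary and $\Gamma=0$. If moreover $\int|\omega|\log(2+|x|)\,dx<\infty$, then $\Delta\psi=F(\psi)$ on $\R^2$, where $F$ is continuous on the range of $\psi$ and of class $\Q$ in its interior.
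\end{itemize}
\end{theorem}

\begin{remark}
Thus \eqref{sign} can be dropped entirely for analytic vortices that rotate or have non-zero circulation. In the rotating case the proof does not use integrability of $\omega$. It only needs $u\to0$ at infinity.
\end{remark}

For localized vortices the second alternative can be described precisely. We call a function \emph{rapidly decreasing} if it is $O(|x|^{-N})$ for every $N$.

\begin{theorem}\label{solitons}
In Theorem \ref{main}, suppose that $\omega$ is rapidly decreasing and not radial, and normalize $\psi$ to vanish at infinity. Then $\psi$ changes sign, decays exponentially, and solves
\begin{equation}\label{field}
\Delta\psi=F(\psi),\qquad F(0)=0,\qquad F'(0)>0 .
\end{equation}
\end{theorem}

\begin{remark}
Conversely, every smooth solution of \eqref{field} that tends to zero at infinity is a stationary flow with exponentially decaying vorticity. Non-radial solutions exist for $F(s)=s-s^3$, by a theorem of Musso, Pacard, and Wei \cite{MPW}, and they are analytic. Hence both alternatives in Theorem \ref{main} occur.
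\end{remark}

The same method treats bounded domains of any finite connectivity.

\begin{theorem}\label{bounded}
Let $\Omega\subset\R^2$ be a bounded domain whose boundary has $n$ connected components. Let $\psi$ be of class $\Q$ near $\bar\Omega$, be constant on each component of $\partial\Omega$, and satisfy $\{\psi,\Delta\psi\}=0$ in $\Omega$. Then one of the following holds.
\begin{itemize}
\item $\psi$ is radial, and each component of $\partial\Omega$ lies on a circle about its center.
\item There are disjoint, relatively open sets $W_1,\dots,W_m\subset\bar\Omega$, with $m\le n$, and functions $F_i$ of class $\Q$ such that $\Delta\psi=F_i(\psi)$ on $W_i$. Each $W_i$ contains a component of $\partial\Omega$, and every point outside $\bigcup W_i$ is a stagnation point.
\end{itemize}
If $m=1$, then \eqref{SL} holds on all of $\bar\Omega$, with $F$ continuous on the range of $\psi$ and of class $\Q$ in its interior.
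\end{theorem}

\begin{remark}
For $n=1$ and analytic $\psi$ this is the theorem of \cite{EHSX}. The annular example in \cite[Section 4.3]{EHSX} has $m=n=2$.
\end{remark}

The next statement answers the regularity question of \cite{EHSX} within the Denjoy--Carleman scale.

\begin{proposition}\label{sharp}
If $\Q$ is not quasianalytic, then Theorems \ref{main}, \ref{solitons}, and \ref{bounded} are false. There are non-radial relative equilibria of class $\Q$ with $\Gamma\neq0$ and any prescribed angular velocity, and Theorem \ref{bounded} fails in every domain.
\end{proposition}

Theorem \ref{main} also restricts the ways in which a time-dependent flow can settle.

\begin{corollary}\label{dyn}
Let $\omega(t)$ solve \eqref{EE} with Schwartz initial data and $\Gamma\neq0$. Suppose that, up to rigid motions, $\omega(t_n)$ converges in $L^1$ to a relative equilibrium $\omega_*$, and that
\begin{equation}\label{unif}
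\sup_n\|\partial^\gamma\omega(t_n)\|_{L^\infty}\le C^{|\gamma|+1}|\gamma|!\qquad\text{for all }\gamma .
\end{equation}
Then $\omega_*$ is radial, and $\omega(0)$ has no non-degenerate saddle point.
\end{corollary}

For instance, two well separated Gaussian vortices of the same sign cannot approach any rigidly moving state while remaining uniformly analytic.

\subsection{Main Ideas}
\subsubsection{Laws and cells}
Near a point where $\nabla\Psi\ne0$, equation \eqref{SE} says that $\Delta\Psi=F(\Psi)$. Two ideas of \cite{EHSX} are basic for us: this relation can be continued until it meets a wall of stagnation points, and such a wall leads to an overdetermined problem. In \cite{EHSX} the walls are studied through the structure of analytic sets, and an innermost wall is selected. We instead continue $F$, as a function of one variable, to its maximal interval $(\alpha,\beta)$, and consider the corresponding component of $\{\alpha<\Psi<\beta\}$. We call this a cell. The gradient vanishes on the boundary of a cell, and $\Psi$ lies between $\alpha$ and $\beta$ inside it by definition. Brock's continuous Steiner symmetrization \cite{Brock} therefore applies with no information about the walls. It follows that every cell of a non-radial flow must reach the boundary of the domain or infinity.

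\subsubsection{Symmetrization from infinity}
If $\Gamma\ne0$, only one cell of a stationary flow can reach infinity, so a non-radial flow would solve \eqref{SL} on $\R^2$. We truncate $\psi$ at a distant level and symmetrize, as is done under other hypotheses in \cite{FWZ,DER}. The error is cubic in the velocity, while integrability of $\omega$ controls the rescaled velocity only in $L^p$ with $p<2$. The gap is closed by the equation. The isoperimetric inequality bounds the primitive of $F$, in the spirit of \cite{Lions,FWXZ}. The exponential integrability estimate of Brezis and Merle \cite{BM} turns this into a local $L^2$ bound for the Bernoulli function, and the momentum balance then bounds the rescaled velocity in $L^4$.

\subsubsection{Moving planes}
For a rotating flow, the term $-\frac c2|x|^2$ lets us start moving planes with no information about $F$ at infinity. The function $F$ may be singular at the extreme value of $\Psi$, but, as observed in \cite{EHSX}, the singularity has the favorable sign. We use the maximum principle on sets of small measure \cite{BN}, and quasianalyticity replaces the strong maximum principle.

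\subsection{Organization of the Paper}
Section \ref{sec:facts} introduces cells and describes $F$ near the ends of its interval. Section \ref{sec:cells} treats compact cells and proves Theorem \ref{bounded}. Section \ref{sec:plane} treats the whole plane and contains the remaining proofs. The results quoted from the literature on symmetrization and unique continuation are stated in the appendices.

\section{Facts about $\{\psi,\Delta\psi\}=0$}\label{sec:facts}

We use the following standard properties of $\Q$; see \cite[Section 4]{BiM}. The class contains the analytic functions and is closed under sums, products, differentiation, composition, and inversion of local diffeomorphisms. By the Denjoy--Carleman theorem, a non-quasianalytic class contains cutoff functions, while a quasianalytic class has the property
\begin{equation}\label{UC}\tag{UC}
\text{if $f\in\Q(U)$ is flat at a point and $U$ is connected, then $f\equiv0$.}
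\end{equation}
In the latter case the zero set of a function $f\not\equiv0$ on a connected set $U\subset\R^2$ has measure zero. Indeed, it is contained in the countable union of the smooth curves $\{\partial^\gamma f=0,\ \nabla\partial^\gamma f\ne0\}$.

From now until Section \ref{sec:counter}, $\Q$ is quasianalytic. In this section $O\subset\R^2$ is open and connected, and $\psi\in\Q(O)$ is a non-constant solution of $\{\psi,\Delta\psi\}=0$. Its non-critical points are dense.

\subsection{Laws and Cells}
By \eqref{UC}, any two extensions of a germ of class $\Q$ to open intervals agree where both are defined. Each germ therefore has a unique maximal extension.

\begin{definition}
A \emph{law} is a function $F\in\Q((\alpha,\beta))$, where $-\infty\le\alpha<\beta\le\infty$, that has no extension of class $\Q$ to a larger open interval. A \emph{cell} with law $F$ is a connected component $W$ of $\{x\in O:\alpha<\psi(x)<\beta\}$ on which $\Delta\psi=F(\psi)$.
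\end{definition}

Replacing $\psi$ by $-\psi$ preserves the cells and replaces $F(s)$ by $-F(-s)$. Statements about $\alpha$ thus have counterparts for $\beta$.

\begin{lemma}\label{cells}
Every non-critical point belongs to a cell, and distinct cells are disjoint. If $W$ is a cell and $x\in\partial W\cap O$, then $\psi(x)\in\{\alpha,\beta\}$ and $\nabla\psi(x)=0$.
\end{lemma}

\begin{proof}
Suppose that $\nabla\psi(x)\ne0$. On a neighborhood $U$ of $x$ we have $\Delta\psi=f(\psi)$, where $f$ is defined on an open interval. Restricting to a segment transversal to the level curves shows that $f\in\Q$. Let $F$ be the law extending $f$. The function $\Delta\psi-F(\psi)$ is of class $\Q$ on $\{\alpha<\psi<\beta\}$ and vanishes near $x$. By \eqref{UC}, it vanishes on the component containing $x$, which is therefore a cell.

If two cells meet, they share a non-critical point. Their laws then agree on an interval, so the laws and the cells coincide.

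Let $x\in\partial W\cap O$. Then $\psi(x)\in[\alpha,\beta]$, and $\psi(x)\notin(\alpha,\beta)$ because $W$ is a component of an open set. If $\nabla\psi(x)\ne0$, take $U$ and $f$ as above. Then $f=F$ on the non-empty open set $\psi(U\cap W)$, so $f$ extends $F$ past $\psi(x)$. This contradicts maximality.
\end{proof}

\subsection{Behavior at the Endpoints}

\begin{lemma}\label{endpoint}
Let $W$ be a cell, and suppose that $\psi=\alpha$ at some point of $\partial W\cap O$. Then there are an integer $d\ge2$, a number $\kappa>0$, and a function $H$, smooth near $0$, such that
\[
F(\alpha+\tau^d)=H(\tau)=\kappa\tau^{d-2}+O(\tau^{d-1})\qquad\text{for small }\tau>0 .
\]
\end{lemma}

\begin{proof}
Take $y\in W$ close to the given point, and let $x_0$ be a point of $\partial W$ nearest to $y$. Then $x_0$ is also close to the given point, so $\psi(x_0)=\alpha$ and $\nabla\psi(x_0)=0$. Moreover, $x_0$ lies on the boundary of an open disk contained in $W$. Let $\Pi$ be the open half-plane of vectors that point into this disk at $x_0$.

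By \eqref{UC}, the Taylor series of $\psi-\alpha$ at $x_0$ has a first non-zero homogeneous term $P$, of degree $d\ge2$. Since $\psi>\alpha$ in $W$, we have $P\ge0$ on $\Pi$. Fix $e\in\Pi$ with $P(e)>0$. Then
\[
\psi(x_0+te)=\alpha+\tau(t)^d,
\]
where $\tau$ is smooth near $t=0$, $\tau(0)=0$, and $\tau'(0)=P(e)^{1/d}$. Define $H$ by
\begin{equation}\label{defH}
H(\tau(t))=\Delta\psi(x_0+te)=t^{d-2}\Delta P(e)+O(t^{d-1}).
\end{equation}
For small $t>0$ the point $x_0+te$ is in $W$. This gives the asserted formula with $\kappa=\Delta P(e)/P(e)^{1-2/d}$.

The formula shows that $\kappa$ does not depend on $e$, and the admissible vectors $e$ are dense in $\Pi$. If $\kappa\le0$, then $P$ is a non-zero, non-negative superharmonic function on $\Pi$ with $P(0)=0$ and $\nabla P(0)=0$. This contradicts the Hopf lemma.
\end{proof}

\begin{lemma}\label{dense}
Let $U\subset O$ be open and connected, and let $W$ be a cell such that $W\cap U$ is dense in $U$. Then its law extends continuously to $\psi(U)$, and $\Delta\psi=F(\psi)$ on $U$. For every compact interval $J\subset\psi(U)$ there is a constant $C_J$ such that $F(s)+C_Js$ is non-decreasing on $J$.
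\end{lemma}

\begin{proof}
By density, $\psi(U)\subset[\alpha,\beta]$. If an endpoint is attained in $U$, it is attained on $\partial W$, and Lemma \ref{endpoint} applies with $x_0\in U$. Hence $F$ extends continuously, and the equation holds on $U$ by continuity.

It remains to bound $F'$ from below near an attained endpoint. By symmetry we consider $\alpha$. If $d\ge3$, then $H'(\tau)>0$ for small $\tau>0$, so $F$ is increasing near $\alpha$. If $d=2$, then \eqref{defH} and the equation on $U$ give $H(\tau)=F(\alpha+\tau^2)$ for both signs of $\tau$. Thus $H$ is even, and $F'(\alpha+\tau^2)=H'(\tau)/2\tau$ is bounded.
\end{proof}

\section{Structure of the Set of Cells}\label{sec:cells}

\subsection{A Symmetry Criterion}
For a non-negative, compactly supported Lipschitz function $w$, let $w^t$ denote its continuous Steiner symmetrization in a given direction, and put
\[
D_t(w)=\int|\nabla w|^2-\int|\nabla w^t|^2 .
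\]
The properties (S1)--(S4) used below are listed in Appendix \ref{app:steiner}.

\begin{lemma}\label{deficit}
Let $w\ge0$ be of class $C^{1,1}$ and supported in $\bar B_R$. Let $G$ be a bounded function on $[0,\max w]$ with finitely many discontinuities. Then, in every direction,
\begin{equation}\label{err}
\limsup_{t\downarrow0}\frac{D_t(w)}t\le 2R\int|\Delta w-G(w)|\,|\nabla w|\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta_t=(w^t-w)/t$. These functions are supported in $\bar B_R$. By (S3) they are uniformly bounded, and $\limsup_{t\downarrow0}|\delta_t|\le R|\nabla w|$ at every point. By convexity,
\[
D_t(w)\le-2\int\nabla w\cdot\nabla(w^t-w)=2t\int\Delta w\,\delta_t .
\]
Set $G_t=\int_0^1G(w+\sigma(w^t-w))\,d\sigma$. Equimeasurability, applied to the primitive of $G$ that vanishes at $0$, gives $\int G_t\delta_t=0$. Therefore
\[
\frac{D_t(w)}t\le2\int|\Delta w-G_t|\,|\delta_t|\,dx .
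\]
Since $\nabla w=0$ almost everywhere on each level set, we have $G_t\to G(w)$ at almost every point where $\nabla w\ne0$. Where $\nabla w=0$ we have $\delta_t\to0$. The integrand is uniformly bounded, so the reverse Fatou lemma gives \eqref{err}.
\end{proof}

\begin{lemma}\label{truncation}
Let $v\in\Q(\R^2)$ and $k<\sup v$. Suppose that the right side of \eqref{err} can be made arbitrarily small by a choice of $G$, $R$, and $w=\phi(v)$, where $\phi$ is non-decreasing and $\phi'=1$ on $[k,\infty)$. Then $v$ is radial.
\end{lemma}

\begin{proof}
We have $(v-k)_+=(w-\phi(k))_+$. By (S1) and (S2),
\[
D_t(w)=D_t\big((v-k)_+\big)+D_t\big(\min\{w,\phi(k)\}\big)\ge D_t\big((v-k)_+\big)\ge0 .
\]
Hence $D_t((v-k)_+)=o(t)$ in every direction. By (S4), there is a point $z$ such that $(x-z)^\perp\cdot\nabla v$ vanishes on an open annulus. By \eqref{UC}, it vanishes everywhere.
\end{proof}

\subsection{Rigidity of Compact Cells}

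\begin{proposition}\label{compact}
Let $\psi$ and $O$ be as in Section \ref{sec:facts}. If the closure of some cell is a compact subset of $O$, then $\psi$ is radial.
\end{proposition}

\begin{proof}
Let $W$ be such a cell. Since $\nabla\psi=0$ on $\partial W$, the field $\mathbf 1_W\nabla\psi$ is Lipschitz on $\R^2$. Its derivative vanishes almost everywhere outside $W$, so its curl is zero. It is therefore the gradient of a function $v\in C^{1,1}(\R^2)$. As $W$ is connected, we can arrange that $v=\psi$ on $W$.

If $x\notin W$, the segment from $x$ to a nearest point of $\bar W$ avoids $W$, so $v$ is constant along it. Thus $v(x)\in\{\alpha,\beta\}$. Also, $v$ is constant outside a large disk. After changing the sign of $\psi$ if necessary, we may assume that this constant is $\alpha$.

The function $w=v-\alpha$ is non-negative and compactly supported, and $W=\{0<w<\beta-\alpha\}$. On $[0,\max w]$ define $G(s)=F(\alpha+s)$ if $0<s<\beta-\alpha$, and $G(s)=0$ otherwise. Then $\Delta w=G(w)$ almost everywhere. The function $G$ has at most two discontinuities, and $|G|\le\max_{\bar W}|\Delta\psi|$. Lemma \ref{deficit} and (S2) give $D_t(w)=o(t)$ in every direction. By (S4), $w$ is radial on an open annulus contained in $\{0<w<\max w\}\subset W$. By \eqref{UC}, $\psi$ is radial.
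\end{proof}

\subsection{The proof of Theorem \ref{bounded}}
Let $O$ be a connected open neighborhood of $\bar\Omega$ on which $\psi\in\Q$. By \eqref{UC}, the bracket vanishes on $O$. If $\psi$ is constant, the second alternative holds with $F_1=0$, so we assume that it is not.

Suppose that $\psi$ is radial about $z$. Locally it is a non-constant function of $|x-z|$ of class $\Q$, and such a function of one variable has discrete level sets. Hence $|x-z|$ is constant on each component of $\partial\Omega$.

Suppose that $\psi$ is not radial, and let $W$ be a cell that meets $\Omega$. By Proposition \ref{compact}, $W$ is not contained in $\Omega$, so it meets a component $K$ of $\partial\Omega$. Since $K$ is connected and $\psi$ is constant on it, $K\subset W$. Cells are disjoint, so at most $n$ of them meet $\Omega$. By Lemma \ref{cells}, their intersections with $\bar\Omega$ have the required properties.

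If there is only one such cell, it is dense in $\bar\Omega$. Lemma \ref{endpoint} extends its law continuously to any endpoint attained on $\bar\Omega$, and \eqref{SL} follows by continuity. \qed

\section{Behavior at Infinity and the Proof of the Main Theorem}\label{sec:plane}

From now on $O=\R^2$. We fix a smooth function $\eta$ with $\eta=0$ on $(-\infty,0]$, $\eta'>0$ on $(0,\infty)$, and $\eta'=1$ on $[1,\infty)$.

\begin{lemma}\label{proper}
Let $v\in\Q(\R^2)$ be a non-radial solution of $\{v,\Delta v\}=0$ with $v\to-\infty$ at infinity. Then $v$ has exactly one cell, and the conclusions of Lemma \ref{dense} hold with $U=\R^2$.
\end{lemma}

\begin{proof}
By Proposition \ref{compact}, every cell $W$ is unbounded, so its law has $\alpha=-\infty$. The exterior of a large disk is connected, lies in $\{v<\beta\}$, and meets $W$. It is therefore contained in $W$. Thus any two cells meet. The unique cell contains all non-critical points, so it is dense.
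\end{proof}

\subsection{The Translating Case}

\begin{proposition}\label{translate}
If the solution in Theorem \ref{main} translates with non-zero velocity, then $\omega\equiv0$.
\end{proposition}

\begin{proof}
After a rotation and a scaling, $\nabla\Psi\to(0,1)$ at infinity. Choose $\rho$ so that $\partial_2\Psi>\frac12$ outside $B_\rho$, and let $s>s_0:=\max_{\bar B_\rho}\Psi$. On each vertical line $\Psi$ goes from $-\infty$ to $+\infty$, and it has positive derivative wherever it equals $s$. Hence $\{\Psi=s\}$ is a smooth graph over the whole $x_1$-axis. By \eqref{SE}, $\omega$ takes a constant value $f(s)$ on this graph. Changing variables from $x_2$ to $s$ gives
\[
\int_\R\int_{s_0}^\infty|f(s)|\,ds\,dx_1\le\|\nabla\Psi\|_{L^\infty}\|\omega\|_{L^1}<\infty .
\]
So $f=0$, and $\omega$ vanishes on an open set. We conclude by \eqref{UC}.
\end{proof}

\subsection{The Rotating Case}

\begin{proposition}\label{rotate}
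Let $v=-\frac12|x|^2+\varphi\in\Q(\R^2)$ satisfy $\{v,\Delta v\}=0$, where $\nabla\varphi\to0$ at infinity. Then $v$ is radial.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{proper}, $\Delta v=F(v)$ on $\R^2$, with the one-sided bound on $F$ from Lemma \ref{dense}. For $\lambda>0$ let $\Sigma_\lambda=\{x_1>\lambda\}$ and $x^\lambda=(2\lambda-x_1,x_2)$. On $\Sigma_\lambda$ we have
\[
h_\lambda(x):=v(x^\lambda)-v(x)=2(x_1-\lambda)\big(\lambda-A_\lambda(x)\big),
\]
where $A_\lambda(x)$ is the average of $\partial_1\varphi$ over the segment from $x^\lambda$ to $x$. In particular, $h_\lambda>0$ on $\Sigma_\lambda$ when $\lambda>\|\nabla\varphi\|_{L^\infty}$.

We also have $A_\lambda(x)\to0$ as $|x|\to\infty$, uniformly in $\lambda$. Indeed, for fixed $\rho$, the segment either avoids $B_\rho$ or has length at least $|x|-\rho$, of which at most $2\rho$ lies in $B_\rho$.

Define
\[
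\lambda_0=\inf\{\lambda>0: h_\mu\ge0\text{ on }\Sigma_\mu\text{ for all }\mu\ge\lambda\},
\]
and suppose that $\lambda_0>0$. There is an $R$ such that $h_\lambda>0$ on $\Sigma_\lambda\setminus B_R$ for all $\lambda\ge\lambda_0/2$. The function $h_{\lambda_0}$ is non-negative on $\Sigma_{\lambda_0}$, of class $\Q$, and not identically zero. It is therefore positive almost everywhere there. It follows that the sets
\[
N_\lambda=\{x\in\Sigma_\lambda:h_\lambda(x)<0\}\subset B_R
\]
satisfy $|N_\lambda|\to0$ as $\lambda\uparrow\lambda_0$.

For $x\in B_R$ and $\lambda_0/2\le\lambda\le\lambda_0$, the values $v(x)$ and $v(x^\lambda)$ lie in a fixed compact interval $J\subset v(\R^2)$. Testing the equation for $h_\lambda$ with $h_\lambda\mathbf 1_{N_\lambda}$ and using the Faber--Krahn inequality, we obtain
\begin{align*}
\int_{N_\lambda}|\nabla h_\lambda|^2&=-\int_{N_\lambda}\big(F(v(x^\lambda))-F(v(x))\big)h_\lambda\\
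&\le C_J\int_{N_\lambda}h_\lambda^2\le C|N_\lambda|\int_{N_\lambda}|\nabla h_\lambda|^2 .
\end{align*}
Hence $N_\lambda$ is empty for all $\lambda$ close to $\lambda_0$, contrary to the definition of $\lambda_0$.

Thus $\lambda_0=0$, and $v(-x_1,x_2)\ge v(x_1,x_2)$ for $x_1>0$. The same argument applies in every direction. So $v$ is symmetric about every line through the origin, and is radial after all.
\end{proof}

\subsection{The Stationary Case with Non-Zero Circulation}
Let $\omega$ be stationary with $\Gamma\ne0$. Put $v=-2\pi\psi/\Gamma$ and $f=-\Delta v$, so that $f\in L^1\cap L^\infty$ and $\int f=2\pi$. Let $k(r)$ be the mean of $v$ over $\partial B_r$. Then
\begin{equation}\label{kprime}
rk'(r)=-\frac1{2\pi}\int_{B_r}f\longrightarrow-1\qquad\text{as }r\to\infty .
\end{equation}
We study the rescaled functions
\[
V_R(y)=v(Ry)-k(R)
\]
on the annuli $A=\{1/L<|y|<L\}$, where $L>1$ is arbitrary but fixed. Constants may depend on $L$.

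\begin{lemma}\label{potential}
As $R\to\infty$, $V_R\to-\log|y|$ in $W^{1,1}(A)$. For each $p<\infty$, the integrals $\int_Ae^{p|V_R|}$ are bounded for large $R$. Moreover, $v\to-\infty$ at infinity.
\end{lemma}

\begin{proof}
Let $f_2$ be the restriction of $f$ to $\{R/(2L)<|z|<2LR\}$, and let $f_1=f-f_2$. Then $m_R:=\|f_2\|_{L^1}\to0$. Write $v=v_1+v_2$, where
\[
v_2(x)=\frac1{2\pi}\int\log\frac{4LR}{|x-z|}\,f_2(z)\,dz .
\]
By \eqref{BS},
\[
R\nabla v_1(Ry)=-\frac1{2\pi}\int\frac{y-z/R}{|y-z/R|^2}\,f_1(z)\,dz .
\]
For $y\in A$ the kernel is bounded by $2L$ on the support of $f_1$. By dominated convergence, the right side tends to $-y/|y|^2$ uniformly on $A$. Hence $v_1(R\,\cdot)$, minus its mean over the unit circle, tends to $-\log|y|$ in $C^1(\bar A)$.

By Fubini's theorem, both the $W^{1,1}(A)$ norm of $v_2(R\,\cdot)$ and its mean over the unit circle are $O(m_R)$. This proves the first claim. If $0<pm_R\le2\pi$, Jensen's inequality for the probability measure $|f_2|\,dz/m_R$ gives
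\[
\int_Ae^{p|v_2(Ry)|}\,dy\le\sup_{|\zeta|<2L}\int_A\Big(\frac{4L}{|y-\zeta|}\Big)^{pm_R/2\pi}dy\le C .
\]
If $m_R=0$, then $v_2=0$. This proves the second claim.

Finally, splitting the integral at $|x-z|=1$ gives $|v_2(x)|\le m_R\log(4LR)+C\|f\|_{L^\infty}$ for $|x|=R$. Together with \eqref{kprime}, this yields $v(x)=-(1+o(1))\log|x|$.
\end{proof}

The next lemma is where the global equation improves the convergence.

\begin{lemma}\label{gain}
Suppose that $\Delta v=F(v)$ on $\R^2$, with $F$ continuous. Then $V_R\to-\log|y|$ in $W^{1,3}_{\mathrm{loc}}(\R^2\setminus\{0\})$, and hence locally uniformly on $\R^2\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $a(s)=|\{v>s\}|$, which is finite by Lemma \ref{potential}. For a regular value $s$, the isoperimetric and Cauchy--Schwarz inequalities and the divergence theorem give
\[
4\pi a(s)\le\int_{\{v=s\}}|\nabla v|\int_{\{v=s\}}\frac1{|\nabla v|}\le\|f\|_{L^1}\int_{\{v=s\}}\frac1{|\nabla v|}.
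\]
Multiply by $|F(s)|$ and integrate. By Sard's theorem and the coarea formula,
\[
4\pi\int_{-\infty}^{\max v}|F(s)|\,a(s)\,ds\le\|f\|_{L^1}^2 .
\]
Since $a$ is non-increasing, the primitive $\Phi(s)=\int_{-\infty}^sF$ is well defined, and
\begin{equation}\label{Phi}
|\Phi(s)|\le C/a(s)\qquad\text{for }s<\max v .
\end{equation}

We next bound $a$ from below. The function $-\log|y|$ is positive on $\{\frac12<|y|<1\}$, a set of area greater than $1$. By Lemma \ref{potential} and \eqref{kprime}, there is an $r_0$ such that
\[
a(k(r))\ge r^2,\qquad k'(r)\le-\frac1{2r}\qquad\text{for }r\ge r_0 .
\]
Let $y\in A$ and let $R$ be large. Then $v(Ry)\le k(r_0)$, so $v(Ry)=k(r)$ for some $r\ge r_0$. If $r\le R$, then $V_R(y)=k(r)-k(R)\ge\frac12\log(R/r)$. In either case $r\ge Re^{-2|V_R(y)|}$. By \eqref{Phi}, the function $g_R(y)=R^2\Phi(v(Ry))$ satisfies
\[
|g_R|\le Ce^{4|V_R|}\qquad\text{on }A .
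\]
Lemma \ref{potential} shows that $g_R$ is bounded in $L^2(A)$.

Let $\partial$ and $\bar\partial$ be the complex derivatives. The equation gives
\[
\bar\partial\big((\partial v)^2\big)=\tfrac12F(v)\,\partial v=\tfrac12\partial\big(\Phi(v)\big),
\]
and so $\bar\partial((\partial V_R)^2)=\frac12\partial g_R$. Let $T$ be the Beurling transform, which is an isometry of $L^2$ and satisfies $\bar\partial T=\partial$. Then
\[
h_R=(\partial V_R)^2-\tfrac12T(g_R\mathbf 1_A)
\]
is holomorphic in $A$. The integrals $\int_A|h_R|^{1/2}$ are bounded, because $\nabla V_R$ is bounded in $L^1(A)$. Since $|h_R|^{1/2}$ is subharmonic, $h_R$ is bounded on compact subsets of $A$, uniformly for large $R$. Hence $\nabla V_R$ is bounded in $L^4_{\mathrm{loc}}(A)$. Interpolating with the convergence in $W^{1,1}(A)$ proves the lemma.
\end{proof}

\begin{proposition}\label{circulation}
If the solution in Theorem \ref{main} is stationary and $\Gamma\ne0$, then it is radial.
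\end{proposition}

\begin{proof}
Suppose not. By Lemmas \ref{potential} and \ref{proper}, $\Delta v=F(v)$ with $F$ continuous, so Lemma \ref{gain} applies. In particular, $v(x)-k(|x|)\to0$ at infinity. By \eqref{kprime}, $k$ is eventually decreasing, and $k(\theta R)-k(R)\to-\log\theta$ for each $\theta>0$. Since $\log4>1$, it follows that for large $R$
\begin{equation}\label{window}
v<k(R)\ \text{ outside }B_{2R},\qquad v>k(R)+1\ \text{ in }B_{R/4}.
\end{equation}

Let $w=\eta(v-k(R))$, which is supported in $\bar B_{2R}$. Define a continuous function $G$ on $[0,\max w]$ by
\[
G(\eta(\sigma))=\eta'(\sigma)F(k(R)+\sigma)+\eta''(\sigma)R^{-2}e^{2\sigma},\qquad\sigma\ge0 .
\]
With $\sigma=v-k(R)$ we have
\[
\Delta w-G(w)=\eta''(\sigma)\big(|\nabla v|^2-R^{-2}e^{2\sigma}\big).
\]
By \eqref{window}, this vanishes unless $R/4\le|x|\le2R$. Substituting $x=Ry$, we obtain
\[
R\int|\Delta w-G(w)|\,|\nabla w|\,dx\le C\int_{1/4<|y|<2}\big||\nabla V_R|^2-e^{2V_R}\big|\,|\nabla V_R|\,dy .
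\]
The function $V=-\log|y|$ satisfies $|\nabla V|^2=e^{2V}$, so the right side tends to zero by Lemma \ref{gain}. Lemma \ref{truncation}, applied at the level $\max v-1$, shows that $v$ is radial. This is a contradiction.
\end{proof}

\subsection{The Stationary Case with Zero Circulation}

\begin{proposition}\label{zero}
Let $\psi\in\Q(\R^2)$ be a non-radial solution of $\{\psi,\Delta\psi\}=0$ with $\psi\to0$ at infinity. Then $\psi$ has exactly one cell, and the conclusions of Lemma \ref{dense} hold with $U=\R^2$.
\end{proposition}

\begin{proof}
Let $W$ be a cell. It is unbounded by Proposition \ref{compact}. It suffices to show that $\partial W$ is bounded, for then $W$ contains the exterior of a disk, and any two cells meet.

Suppose that $\partial W$ is unbounded. Since $\psi\in\{\alpha,\beta\}$ on $\partial W$ and $\psi\to0$, one of the endpoints is $0$ and is attained on $\partial W$. We may assume that it is $\alpha$. By Lemma \ref{endpoint}, there are $d\ge2$, $\kappa'>0$, and $\varepsilon\in(0,\beta)$ such that
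\[
F(s)\ge\kappa's^{1-2/d}\qquad\text{for }0<s<\varepsilon .
\]
We now use the non-degeneracy argument familiar from obstacle problems. Choose $\delta\in(0,\varepsilon)$ with $d^2\delta^{2/d}<\kappa'$. Then choose $x_0\in W$ so far away that $\psi<\delta$ on $\bar B_1(x_0)$, and set $b(x)=\delta|x-x_0|^d$. The function $\psi-b$ is positive at $x_0$ and non-positive on the boundary of $W\cap B_1(x_0)$. It therefore has a positive interior maximum. At that point
\[
\Delta\psi\ge\kappa'\psi^{1-2/d}>d^2\delta\,|x-x_0|^{d-2}=\Delta b,
\]
which is impossible.
\end{proof}

\subsection{The proofs of Theorems \ref{main} and \ref{solitons}}

\begin{proof}[Proof of Theorem \ref{main}]
Translating solutions vanish by Proposition \ref{translate}. For a rotating solution, Proposition \ref{rotate} applies to $v=\Psi/c$, so $\omega=\Delta\Psi+2c$ is radial. Stationary solutions with $\Gamma\ne0$ are radial by Proposition \ref{circulation}.

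Suppose that $\Gamma=0$ and that the logarithmic moment is finite. Up to a constant,
\begin{equation}\label{newton}
\psi(x)=\frac1{2\pi}\int\log\frac{|x-z|}{|x|}\,\omega(z)\,dz .
\end{equation}
This tends to zero at infinity. Indeed, on $\{|z|<|x|/2\}$ we may use dominated convergence. On the complement the logarithm is bounded in absolute value by $C\log(2+|z|)+\log^+(1/|x-z|)$, and we use the moment condition and $\omega\in L^2$. Proposition \ref{zero} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solitons}]
By Theorem \ref{main}, the flow is stationary, $\Gamma=0$, and $\Delta\psi=F(\psi)$. Expanding the logarithm in \eqref{newton} gives, in complex notation and for every $N$,
\[
\psi(x)=-\frac1{2\pi}\operatorname{Re}\sum_{j=1}^N\frac1{jx^j}\int z^j\omega(z)\,dz+O(|x|^{-N-1}),
\]
where $dz$ is area measure. If some moment is non-zero, the first non-zero term forces $\psi$ to change sign. Otherwise $\psi$ is rapidly decreasing.

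Suppose that $\psi$ does not change sign, say $\psi\ge0$. Then it is rapidly decreasing. Comparing $\psi$ with its non-negative harmonic replacement in $B_\rho(x)$ gives
\[
|\nabla\psi(x)|\le C\big(\psi(x)/\rho+\rho\|\omega\|_{L^\infty}\big)\qquad\text{for all }\rho>0,
\]
and hence $|\nabla\psi|^2\le C\psi$. For small $\varepsilon>0$ let $w=\varepsilon\eta(\psi/\varepsilon-1)$, which is supported in a ball of radius $R\le C\varepsilon^{-1/12}$. Define $G$ by $G(w)=\eta'(\psi/\varepsilon-1)F(\psi)$. Then
\[
\Delta w-G(w)=\varepsilon^{-1}\eta''(\psi/\varepsilon-1)|\nabla\psi|^2 .
\]
This is bounded uniformly in $\varepsilon$ and vanishes where $\psi>2\varepsilon$. The right side of \eqref{err} is thus at most $CR^3\varepsilon^{1/2}\le C\varepsilon^{1/4}$. By Lemma \ref{truncation} with $k=\frac12\max\psi$, the function $\psi$ is radial, which is a contradiction.

So $\psi$ changes sign, and $F$ is of class $\Q$ near $0$. Since $\omega\to0$, we have $F(0)=0$. Since $\omega\not\equiv0$, property \eqref{UC} gives $|F(s)|\ge c_0|s|^j$ near $0$, for some $j\ge1$ and $c_0>0$. Hence $\psi$ is rapidly decreasing, and
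\[
\Delta\psi=(F'(0)+q)\psi
\]
near infinity, where $q=O(|\psi|)$ is rapidly decreasing. If $F'(0)\le0$, then Proposition \ref{ucinf} and \eqref{UC} give $\psi\equiv0$. Therefore $F'(0)>0$. Exponential decay follows by comparison with $Ce^{-\mu|x|}$, where $0<\mu<\sqrt{F'(0)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dyn}]
By \eqref{unif} and interpolation, all derivatives converge uniformly on $\R^2$. The limit is analytic, bounded, and integrable, and its derivatives tend to zero at infinity. Its stream function is analytic and its circulation is $\Gamma$, so it is radial by Theorem \ref{main}.

Suppose that $\omega(0)$ has a non-degenerate saddle. The flow maps preserve area, so each $\omega(t_n)$ has a critical point with the same negative Hessian determinant. After the rigid motions these points stay bounded, because $D^2\omega_*\to0$ at infinity. Hence $\omega_*$ has a critical point with negative Hessian determinant. A radial function has no such point.
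\end{proof}

\subsection{Counterexamples}\label{sec:counter}
The constructions below use the familiar gluing of radial flows; compare \cite{EHSX,EFR2}.

\begin{proof}[Proof of Proposition \ref{sharp}]
The class $\Q$ now contains a non-zero function $\chi$, radial about the origin and supported in $B_1$.

Fix $c\in\R$. Choose a compactly supported $\omega_0\in\Q$, radial about the origin, with $\omega_0=2c$ on $B_1$ and $\int\omega_0\ne0$. Its stream function $\psi_0$ is of class $\Q$, and $\psi_0-\frac c2|x|^2$ is constant on $B_1$. Put
\[
\psi(x)=\psi_0(x)+\chi\big(4x-(2,0)\big).
\]
Then $\Psi=\psi-\frac c2|x|^2$ is radial about $(\frac12,0)$ on $B_1$, and radial about the origin outside $B_{3/4}$. So \eqref{SE} holds. The vorticity is compactly supported and not radial, and $\Gamma\ne0$. This contradicts the conclusions of Theorems \ref{main} and \ref{solitons}.

In a domain with $n$ boundary components, take
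\[
\psi(x)=\sum_{i=0}^n\chi\big((x-z_i)/\varepsilon_i\big),
\]
where the disks $\bar B_{\varepsilon_i}(z_i)\subset\Omega$ are disjoint and have distinct radii. This is a non-radial steady flow. Choose $y$ with $\nabla\chi(y)\ne0$ and $\Delta\chi(y)\ne0$. At the $n+1$ non-critical points $z_i+\varepsilon_iy$, the function $\psi$ takes one value, while $\Delta\psi$ takes $n+1$ distinct values. So $n$ functions $F_i$ do not suffice.
\end{proof}

\section{Conclusion and Future Directions}

\subsection{Time-Dependent Vortices}
Our results concern vortices that move rigidly. The conjectures of \v Sver\'ak and Shnirelman on long-time behavior, as formulated in \cite{DE}, involve all solutions with precompact orbits, and we do not resolve them. Theorem \ref{main} suggests a definite question in that direction: must a localized, analytic, time-periodic solution with $\Gamma\ne0$ be radial? Such a solution need not satisfy an equation of the form \eqref{SE} in any frame, so a new idea is required.

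\subsection{Further Questions}
We do not know whether the logarithmic moment can be removed from the second alternative of Theorem \ref{main}, or whether $m=n$ can occur in Theorem \ref{bounded} when $n\ge3$. It would also be interesting to decide whether a non-radial solution of \eqref{field} can be stable as an Euler flow. If none is, then by Theorem \ref{solitons} every stable, localized, analytic relative equilibrium is radial.

\appendix

\section{Continuous Steiner Symmetrization}\label{app:steiner}
We recall Brock's construction \cite{Brock}; see also the summaries in \cite[Section 2]{FWZ} and \cite[Section 3]{DER}. An interval of $\R$ with midpoint $m$ is translated so that its midpoint at time $t$ is $e^{-t}m$. In a finite union of intervals each one moves in this way, and intervals that touch are merged. A bounded open set is treated as an increasing union of such sets. Given a unit vector $e$, the function $w^t$ is obtained by applying this motion to every set $\{w>s\}$, $s>0$, on every line parallel to $e$, with coordinate $x\cdot e$.

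Let $w\ge0$ be Lipschitz and supported in $\bar B_R$.
\begin{enumerate}
\item[(S1)] The function $w^t$ is Lipschitz, supported in $\bar B_R$, and equimeasurable with $w$. If $\phi$ is continuous and non-decreasing with $\phi(0)=0$, then $\phi(w)^t=\phi(w^t)$.
\item[(S2)] $D_t(w)\ge0$ \cite[Theorem 3.2]{Brock}.
\item[(S3)] $\displaystyle\min_{|h|\le Rt}w(x+he)\le w^t(x)\le\max_{|h|\le Rt}w(x+he)$.
\item[(S4)] Suppose that $w$ is $C^1$ on $E=\{0<w<\max w\}$ and that $D_t(w)=o(t)$ as $t\downarrow0$ for every $e$. Then $E\cap\{\nabla w\ne0\}$ is a countable union of disjoint open annuli, on each of which $w$ is a function of the distance to the center \cite[Theorems 6.1 and 6.2]{Brock}.
\end{enumerate}
Property (S3) follows from the construction: all midpoints stay in $[-R,R]$, so no interval is displaced by more than $Rt$. In (S4) there is at least one annulus whenever $w\not\equiv0$.

\section{Unique Continuation at Infinity}

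\begin{proposition}\label{ucinf}
Let $\psi$ be a rapidly decreasing $C^2$ solution of $\Delta\psi+\lambda\psi=q\psi$ outside a disk, where $\lambda\ge0$ and $q$ is continuous and rapidly decreasing. Then $\psi$ vanishes near infinity.
\end{proposition}

For $\lambda>0$ this is a case of Kato's theorem \cite{Kato}, which only requires $\psi\in L^2$ and $q=o(1/|x|)$. For $\lambda=0$, the function $\tilde\psi(x)=\psi(x/|x|^2)$ solves $\Delta\tilde\psi=\tilde q\tilde\psi$ near the origin, where $\tilde q(x)=|x|^{-4}q(x/|x|^2)$ is bounded. The singularity at the origin is removable, and $\tilde\psi$ vanishes there to infinite order. Carleman's strong unique continuation theorem for bounded potentials \cite{Carleman} gives $\tilde\psi=0$ near the origin.

\end{document}
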